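\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CBB}{\text{\rm CBB}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cone}{Cone}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove a splitting theorem in which the line is replaced by a singular, curved space. If the asymptotic cone of a nonnegatively curved Alexandrov space has the cone over the Cayley plane as a factor, then so does the space itself. We also prove a local form, independent of dimension: this singularity persists in every Alexandrov space that approximates it under a lower curvature bound. Consequently, certain warped products with Cayley plane fiber are not limits of Riemannian manifolds with a lower curvature bound, even if the dimensions tend to infinity, and Riemannian manifolds are nowhere dense among Alexandrov spaces.
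\end{abstract}

\title{A splitting theorem for the Cayley cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This paper exhibits a singular space that can take the place of the line in the splitting theorem. By the theorems of Toponogov and Milka, a nonnegatively curved space splits off $\R$ whenever its asymptotic cone does. We show that the same is true of the cone over the Cayley plane. We also show that the singularity of this cone survives every small perturbation that respects a lower curvature bound, however much the dimension is raised.

The motivation is the problem of locating Riemannian manifolds among Alexandrov spaces. Alexander and Bishop \cite{ab} determined exactly which warped products have a curvature bound. Vanishing warping functions give a large supply of singular examples, and one wants to know whether these are limits of manifolds with a lower curvature bound. Questions of this kind go back to \cite{bgp}.

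Without collapse there are topological obstructions \cite{k02}. With collapse, Petersen, Wilhelm and Zhu \cite{pwz} showed that orbit spaces are limits, but that the suspension of the Cayley plane is not a limit of $n$-manifolds of curvature $\ge\delta>1/4$. Guijarro and Kapovitch \cite{gk} obtained similar restrictions on the ideal boundary of a single nonnegatively curved manifold. Kapovitch \cite{k05} records the conjecture that some Alexandrov space is not a limit, and proves that a collapse to this suspension must lose at least $8$ dimensions.

That conjecture concerns manifolds of a fixed dimension, and is a special case of Theorem \ref{thm:non}. Our results allow the approximating spaces to be singular and of unbounded dimension. So neither Gromov compactness nor induction on dimension is available. Instead we prove an exact rigidity statement for blow-ups, and use it to carry an approximate copy of the cone from each scale to a smaller one without accumulating error.

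Several ingredients are adapted from earlier work. Rescaling a collapsing sequence about well-chosen points is a method of \cite{sy,k02}. Flat strips along minimum sets of convex functions come from \cite{cg}, and the study of holonomy between sets at distance $\pi/2$ from \cite{gg}. Our main tool is the gradient flow of Perelman and Petrunin \cite{pt}. The Hopf map provides the center of the cone (Section \ref{sec:min}), and the nonassociativity of the octonions forces the holonomy to be trivial (Section \ref{sec:hol}).

\section{Statement of theorems}

As in \cite{ab}, $X\in\CBB^\kappa$ means that $X$ is a complete, finite-dimensional Alexandrov space of curvature $\ge\kappa$. Convergence is in the pointed Gromov--Hausdorff sense.

Let $P$ be the Cayley plane, with sectional curvature in $[1,4]$ and diameter $\pi/2$. The \emph{Cayley cone} is
\[
C=\cone P=\R_{\ge0}\times_{\id}P\in\CBB^0 .
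\]

\begin{defn}
A space \emph{splits off $C$} if it is isometric to a product $C\times N$, where $N$ may be a point. We call $x\in X$ a \emph{Cayley point} if the tangent cone $T_xX$ splits off $C$.
\end{defn}

\begin{thm}[Splitting]\label{thm:split}
Let $Y\in\CBB^0$. If the asymptotic cone of $Y$ splits off $C$, then $Y$ splits off $C$.
\end{thm}

\begin{thm}[Persistence]\label{thm:persist}
Suppose $X_i\to X$, where $X_i,X\in\CBB^\kappa$ and no bound on $\dim X_i$ is assumed. Let $x\in X$ be a Cayley point. Then there are points $x_i\in X_i$ converging to $x$ such that:
\begin{enumerate}
\item There are maps $P\to\Sigma_{x_i}X_i$ into the spaces of directions whose additive distortion tends to $0$.
\item If $\dim X_i$ is bounded, every subsequential limit of the cones $T_{x_i}X_i$ splits off $C$.
\end{enumerate}
\end{thm}

Call a space \emph{approximable} if it is a limit of complete Riemannian manifolds, of arbitrary and possibly unbounded dimensions, having some common lower bound on sectional curvature.

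\begin{thm}[Non-approximation]\label{thm:non}\
\begin{enumerate}
\item An Alexandrov space with a Cayley point is not approximable.
\item There is $\eps>0$ such that $X$ is not approximable if some $\Sigma_xX$ is within Gromov--Hausdorff distance $\eps$ of $P$.
\item For $\kappa\le0$, the closed Riemannian manifolds of curvature $\ge\kappa$, of all dimensions together, are nowhere dense among the compact $\CBB^\kappa$ spaces.
\end{enumerate}
\end{thm}

\begin{rems}
(a) Suppose $B\times_fP\in\CBB^\kappa$ and $f(p)=0$. By \cite[Lemma 6.1]{ab}, the tangent cone over $p$ is $T_pB\times_{d_pf}P$. We get a Cayley point if $T_pB=N\times\R_{\ge0}$ and $d_pf$ is the last coordinate. This is the borderline case of the slope condition in \cite[Theorem 2.3]{ab}. For instance, the joins $S^k*P$, $k\ge0$, are non-approximable $\CBB^1$ spaces of every dimension $\ge17$.

(b) The theorems fail for the other projective planes. The cones over the real, complex and quaternionic planes are the asymptotic cones of the nonnegatively curved manifolds $(\R^3\times S^1)/\{\pm1\}$, $(\mathbf C^3\times S^1)/S^1$ and $(\mathbf H^3\times S^3)/S^3$.

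(c) Our method depends on right angles in $P$. It does not decide whether the cones over the positively curved flag manifolds are approximable.
\end{rems}

\section{Background and conventions}

\subsection{Curvature bounds}
See \cite{bgp,akp}. We write $|x\,y|$ for distance, $[x\,y]$ for a geodesic, and $\tilde\angle^\kappa[x;y,z]$ for the model angle at $x$. Geodesics are minimizing and have unit speed. \emph{Short} means $1$-Lipschitz.

A \emph{nonnegatively curved space} is a complete geodesic space of curvature $\ge0$, possibly of infinite dimension. In such a space we use monotonicity of model angles, hinge comparison and $(1+3)$-point comparison. Adjacent angles sum to $\pi$, and geodesics do not branch. The function $|q\,\gamma(t)|^2-t^2$ is concave for every local geodesic $\gamma$. The Busemann function $\beta(x)=\lim\,(t-|x\,\gamma(t)|)$ of a ray is convex.

By \cite[Proposition 3.2]{ls}, geodesics $\gamma_k$ from one point and weights $\lambda_k>0$ satisfy
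\begin{equation}\label{eq:ls}
\textstyle\sum_{k,l}\lambda_k\lambda_l\cos\angle(\gamma_k,\gamma_l)\ge0 .
\end{equation}

\begin{lem}\label{lem:ls}
Let $U$ be a set of geodesics from one point of a nonnegatively curved space. Suppose $\theta:U\to S^7$ does not increase angles, and $\theta(U)$ lies in no closed hemisphere. Then $\theta$ preserves angles.
\end{lem}

\begin{proof}
The origin is interior to the convex hull of $\theta(U)$. So any two elements of $U$ belong to a finite family with $\sum\lambda_k\theta(\gamma_k)=0$ and $\lambda_k>0$. Each term of (\ref{eq:ls}) is at most the corresponding term of $|\sum\lambda_k\theta(\gamma_k)|^2=0$. Hence corresponding terms are equal.
\end{proof}

We also need the diameter gap for quotients of $S^7$.

\begin{thm}[\cite{gr}; see also \cite{gllm}]\label{thm:gap}
There is $\eps_1>0$ such that a closed subgroup of $O(8)$ with an $\eps_1$-dense orbit in $S^7$ is transitive on $S^7$.
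\end{thm}

\subsection{The Cayley cone}
See \cite{baez} and \cite[Chapter 3]{besse}. The points of $P$ are the Hermitian $3\times3$ octonionic matrices with $\xi^2=\xi$ and trace $1$, and $\cos^2|\xi\,\eta|_P=\operatorname{Re}\operatorname{tr}(\xi\eta)$. We regard $P$ as the unit sphere about the vertex $o$ of $C$, and set
\[
\langle s\xi,t\eta\rangle=st\cos|\xi\,\eta|_P\ge0,\qquad\text{so that}\qquad|c\,c'|^2=|c|^2+|c'|^2-2\langle c,c'\rangle .
\]
If $\langle c,c'\rangle=0$ we write $c\perp c'$. If $\langle c,c'\rangle>0$, then $[c\,c']$ is unique, varies smoothly with its endpoints, and extends beyond both of them.

A \emph{frame} is a triple $a_1,a_2,a_3\in P$ of mutually orthogonal points. It satisfies $\sum\langle a_j,c\rangle^2=|c|^2$. Every orthogonal pair extends to a frame, and any two points of $P$ are orthogonal to a third. Isometries act transitively on ordered frames, so we may always take $a_1,a_2,a_3$ to be the diagonal idempotents.

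A \emph{quadrant} from $a$ to $a'$, where $a\perp a'$, is the cone over a geodesic of $P$ from $a$ to $a'$. We view it as an isometric embedding $Q:\R_{\ge0}^2\to C$ with $Q(1,0)=a$ and $Q(0,1)=a'$. Every geodesic between nonzero orthogonal points lies in a quadrant.

The quadrants from $a_j$ to $a_k$ are \emph{labelled} by the unit octonions $u\in S^7$: along the corresponding geodesic, the $(k,j)$ entry is a nonnegative multiple of $u$. Reversing a quadrant conjugates its label. The quadrants labelled $u$ and $-u$ are \emph{opposite}. Together they form a copy of $\R^2/\{\pm1\}$.

Any $u,v\in S^7$ lie in an associative subalgebra. Therefore the formula
\[
E_{u,v}(x)=|x|\cdot\frac{\mathbf w\mathbf w^*}{|x|^2},\qquad \mathbf w=(x_1,\;x_2u,\;x_3v)^{\mathsf T},
\]
defines a map $E_{u,v}:\R^3\to C$ with $\langle E_{u,v}(x),E_{u,v}(x')\rangle=|x\cdot x'|$. Its coordinate quadrants have the following labels:
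\begin{equation}\label{eq:labels}
u\ \text{ from $a_1$ to $a_2$},\qquad v\ \text{ from $a_1$ to $a_3$},\qquad v\bar u\ \text{ from $a_2$ to $a_3$}.
\end{equation}
A \emph{flat} is such a map composed with isometries of $C$ and linear isometries of $\R^3$.

For $a\in P$, the set $a^\perp\subset C$ is the cone over a projective line, and $\langle a,\cdot\,\rangle=\dist_{a^\perp}$. A \emph{normal ray} at $c\in a^\perp-\{o\}$ is a short curve $\nu$ with $\nu(0)=c$ and $\langle a,\nu(t)\rangle=t$ for $t\ge0$. The normal rays are the curves $t\mapsto Q(|c|,t)$, where $Q$ is a quadrant from $c/|c|$ to $a$. Their directions fill the unit sphere $S_c$ of the normal space of $a^\perp$, and the labels identify $S_c$ isometrically with $S^7$.

A small distance sphere about $a$ in $P$ is not contractible in $P-\{a\}\simeq S^8$, because it represents the Hopf map.

\begin{lem}\label{lem:valley}
Let $c_0\in a^\perp-\{o\}$. There is $\delta>0$, depending only on $|c_0|$, with the following property. Suppose $|c\,c_0|<\delta$, and $W\subset C$ satisfies $|c\,w|\le1\le\langle a,w\rangle$ for all $w\in W$. If $\dist_W\nu(1)<\delta$ for every normal ray $\nu$ at $c_0$, then $c\in a^\perp$.
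\end{lem}

\begin{proof}
Otherwise $c=E(h,s,0)$ for a flat $E$ with $E(1,0,0)=a$, where $0<h<\delta$ and $c_1=E(0,s,0)$ is near $c_0$. Choose $w\in W$ near $E(-1,s,0)$. Distance from $E(-1,s,0)$ is smooth near $c_1$, and has derivative $1$ along $t\mapsto E(t,s,0)$. So for small $\delta$, distance from $w$ increases along this curve for $0\le t\le h$. Then $1\ge|w\,c|>|w\,c_1|\ge\langle a,w\rangle\ge1$, which is absurd.
\end{proof}

\begin{lem}\label{lem:oct}
If a map $\chi$ from the unit octonions to a group satisfies $\chi(uv)=\chi(u)\chi(v)$, then $\chi$ is trivial.
\end{lem}

\begin{proof}
There are units with $(ij)l=-i(jl)$, so $\chi(-1)=1$. Hence $\chi(x)^2=1$ for each imaginary unit $x$, and orthogonal imaginary units have commuting images. Any two imaginary units $x,y$ lie in a quaternion subalgebra. If $l$ is a unit orthogonal to that subalgebra, then $y=(y\bar l)l$ is a product of imaginary units orthogonal to $x$. Thus $\chi(x)$ commutes with $\chi(y)$. Every unit $u$ has the form $xy$, so $\chi(u^2)=1$. Finally, every unit is a square.
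\end{proof}

\subsection{Gradient flows}
We use the following facts from \cite[\S\S1--2]{pt}. Let $X\in\CBB^\kappa$, $\kappa\le0$. A semiconcave function has a gradient flow. The distance between two of its gradient curves has logarithmic derivative $\le\Lambda$ if the function is $\Lambda$-concave along a geodesic joining them. A gradient curve $\alpha$ of $\dist_z$ has speed $\le1$, and by first variation and hinge comparison,
\begin{equation}\label{eq:grad}
\tfrac{d}{dt}|q\,\alpha|\le\cos\tilde\angle^\kappa[\alpha;z,q]\qquad\text{a.e., for every $q$.}
\end{equation}
For gradient curves of $\frac12\dist_z^2$, both bounds are multiplied by $|z\,\alpha|$.

The \emph{dilation} $\Phi_z^\lambda$, $\lambda\ge1$, is the gradient flow of $\frac12\dist_z^2$ for time $\log\lambda$. It stretches geodesics from $z$ by the factor $\lambda$ as long as they minimize, and $|z\,\Phi_z^\lambda x|\le\lambda|z\,x|$. Since $\frac12\dist_z^2$ is $(1+|\kappa|\rho^2)$-concave on the ball $B(z,\rho)$,
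\begin{equation}\label{eq:lip}
\Phi_z^\lambda\ \text{ is $\lambda e^{2|\kappa|\rho^2}$-Lipschitz on }B(z,\rho/\lambda).
\end{equation}

Finally, Taylor's formula in the hyperbolic plane gives
\begin{equation}\label{eq:taylor}
|x\,z|\cos\tilde\angle^{-1}[x;z,q]\le|x\,q|-|z\,q|+3|x\,z|^2\qquad\text{if }|x\,z|\le\tfrac14,\ |x\,q|\ge\tfrac12 .
\end{equation}

\section{Blow-ups}\label{sec:blow}

If a cone splits off $C$, then passing to asymptotic cones shows that it is a product of $C$ with a cone, vertex going to vertex.

Fix such a product $T\in\CBB^0$. We regard $C$ as a subcone of $T$, with projection $\Pi:T\to C$. Suppose
\[
(X_i,o_i)\to(T,o),\qquad X_i\in\CBB^{\kappa_i},\qquad-1\le\kappa_i\le0,\qquad\kappa_i\to0 .
\]
For $\xi\in P$, choose $q_{\xi,i}\in X_i$ converging to $\xi$, uniformly in $\xi$.

\begin{defn}
Let $p\in B(o_i,\frac14)$ and $0<r<\frac14$. The pair $(p,r)$ is \emph{$\eps$-tight} if there are geodesics $\gamma_\xi$ from $p$ to $q_{\xi,i}$ such that
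\[
\bigl|\,\tilde\angle^0[p;\gamma_\xi(r),\gamma_\eta(r)]-|\xi\,\eta|_P\,\bigr|\le\eps\qquad\text{for all }\xi,\eta\in P .
\]
Suppose $(p_i,r_i)$ is $\eps$-tight, $p_i\to o$ and $r_i\to0$. For a nonprincipal ultrafilter $\omega$, we call the ultralimit $(Y,p)=\lim_\omega(r_i^{-1}X_i,p_i)$ a \emph{blow-up}.
\end{defn}

A blow-up is a nonnegatively curved space. We fix a representing sequence $(z_i)$ for each $z\in Y$, and set
\[
b_\xi(x)=\lim\nolimits_\omega r_i^{-1}\bigl(|p_i\,q_{\xi,i}|-|x_i\,q_{\xi,i}|\bigr).
\]
This function is short. A \emph{$\xi$-ray} is a ray along which $b_\xi$ grows at unit rate. The geodesics $[x_i\,q_{\xi,i}]$ give a $\xi$-ray from every point $x$. Its Busemann function $\beta$ satisfies $\beta\le b_\xi-b_\xi(x)$, with equality at $x$. Hence $b_\xi$ is convex.

By tightness and monotonicity of model angles, there are $\xi$-rays $\gamma_\xi$ from $p$ with
\begin{equation}\label{eq:tight}
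|\gamma_\xi(s)\,\gamma_\eta(t)|\le|s\xi\;\,t\eta|+\eps\min\{s,t\}\qquad\text{for }s,t\ge1 .
\end{equation}

\begin{prop}\label{prop:maps}
A blow-up $Y$ carries the following maps.
\begin{enumerate}
\item For $z\in Y$ and $\lambda\ge1$, there is a $\lambda$-Lipschitz map $\Phi_z^\lambda:Y\to Y$, such that $\Phi_z^1=\id$, $|\Phi_z^\lambda x\;\Phi_z^\mu x|\le|\lambda-\mu|\,|z\,x|$, and
\begin{equation}\label{eq:dil}
|q\;\Phi_z^\lambda x|^2\le\lambda|q\,x|^2+\lambda(\lambda-1)|z\,x|^2-(\lambda-1)|z\,q|^2 .
\end{equation}
In particular, $\Phi_z^\lambda x=q$ if $x\in[z\,q]$ and $|z\,q|=\lambda|z\,x|$. If $h$ is a Busemann function or one of the $b_\xi$, then
\begin{equation}\label{eq:grow}
h(\Phi_z^\lambda x)-h(z)\ge\lambda\,(h(x)-h(z)).
\end{equation}
\item For $z\in Y$, there is a short map $G_z:Y\to C$ with $G_z(z)=o$ and
\begin{equation}\label{eq:G}
b_\xi-b_\xi(z)\le\langle\xi,G_z\rangle\qquad\text{for all }\xi\in P .
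\end{equation}
\item For $\xi\in P$ and $t\ge0$, there is a short map $\Psi_\xi^t:Y\to Y$. The curves $t\mapsto\Psi_\xi^tx$ are short, start at $x$, and satisfy
\begin{gather}
|q\;\Psi_\xi^tx|^2+2t\,\bigl(b_\xi(\Psi_\xi^tx)-b_\xi(q)\bigr)\le|q\,x|^2,\label{eq:down}\\
b_\eta(\Psi_\xi^tx)\ge b_\eta(x)\qquad\text{if }\eta\perp\xi.\label{eq:perp}
\end{gather}
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take the ultralimit of the dilations $\Phi_{z_i}^\lambda$, using (\ref{eq:lip}). For $\alpha(t)=\Phi_z^{e^t}x$, inequality (\ref{eq:grad}) becomes
\[
\tfrac d{dt}|q\,\alpha|^2\le|q\,\alpha|^2+|z\,\alpha|^2-|z\,q|^2 .
\]
Since $|z\,\alpha|\le e^t|z\,x|$, integration gives (\ref{eq:dil}). Sending $q$ to infinity along a ray gives (\ref{eq:grow}) for its Busemann function. The case $h=b_\xi$ follows by using a $\xi$-ray from $x$.

(2) For $\mu>0$, let $\Gamma^\mu(x)\in T$ be the $\omega$-limit of the points $\Phi_{z_i}^{\mu/r_i}x_i$ in the unscaled spaces $X_i$. Inequality (\ref{eq:dil}) holds equally in $T$, and shows that the unscaled maps $\Phi_{z_i}^\lambda$ converge to multiplication by $\lambda$. Hence $\Gamma^\mu=\mu\Gamma^1$. Set $G_z=\Pi\circ\Gamma^1$. By (\ref{eq:lip}), $G_z$ is short.

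Let $\mu$ be small, $\alpha(t)=\Phi_{z_i}^{e^t}x_i$, and $\phi=|q_{\xi,i}\,\alpha|-|q_{\xi,i}\,z_i|$. By (\ref{eq:grad}) and (\ref{eq:taylor}), $\phi'\le\phi+3e^{2t}|z_i\,x_i|^2$ while $e^t\le\mu/r_i$. Thus $\phi(t)\le e^t\phi(0)+3e^{2t}|z_i\,x_i|^2$. In the limit,
\[
|\xi\;\,\mu G_z(x)|-1\le|\xi\;\,\Gamma^\mu(x)|-1\le-\mu\,(b_\xi(x)-b_\xi(z))+3\mu^2|z\,x|^2 .
\]
The left side is $-\mu\langle\xi,G_z(x)\rangle+O(\mu^2)$. Letting $\mu\to0$ gives (\ref{eq:G}).

(3) Take the ultralimit of the gradient flows of $\dist_{q_{\xi,i}}$ for time $r_it$. These functions are $2$-concave near $p_i$, so the limit is short. Along a trajectory $\alpha$, the function $b_\xi$ is nonincreasing, and (\ref{eq:grad}) and (\ref{eq:taylor}) give $\frac d{dt}|q\,\alpha|^2\le2(b_\xi(q)-b_\xi(\alpha))$. Hence (\ref{eq:down}).

Let $\gamma$ be an $\eta$-ray from $x$. By (2), $G_x\gamma(L)=L\eta$, and so $b_\xi(\gamma(L))\le b_\xi(x)$. By (\ref{eq:down}), $|\gamma(L)\;\Psi_\xi^tx|^2\le L^2+2t^2$. Thus $b_\eta(\Psi_\xi^tx)\ge b_\eta(x)+L-\sqrt{L^2+2t^2}$. Now let $L\to\infty$.
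\end{proof}

A ray $\sigma$ from $z$ is \emph{horizontal over $\xi$} if $G_z\sigma(t)=t\xi$. By (\ref{eq:G}), every $\xi$-ray is horizontal over $\xi$. Also, $b_\eta\le b_\eta(z)$ along a horizontal ray over $\xi$ whenever $\eta\perp\xi$.

\subsection*{Approximate geometry}
From now on $Y$ is a blow-up with $\eps\le\eps_0$, where $\eps_0$ is a small absolute constant. The letter $\tau$ denotes a function of $\eps$ alone that tends to $0$ with $\eps$. It may change from line to line.

Let $z\in Y$ and $R\ge1$. On the rescaled space $R^{-1}Y$, consider the short map $R^{-1}G_z$. For $1\le t\le10$, set $\iota(t\xi)=\gamma_\xi(Rt)$. We call the scale $R$ \emph{admissible for $z$} if $R^{-1}G_z\circ\iota$ is $\eps$-close to the identity.

The scale $1$ is admissible for $p$. All large scales are admissible for $z$, because $|G_z\gamma_\xi(t)|\le t+|p\,z|$ and $\langle\xi,G_z\gamma_\xi(t)\rangle\ge t-|p\,z|$.

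At an admissible scale we measure distances in $R^{-1}Y$, write $G$ for $R^{-1}G_z$, and write $x\approx c$ if $|x\;\iota(c)|\le\tau$. By (\ref{eq:tight}), $\iota$ has distortion $\le\tau$.

\begin{lem}\label{lem:shadow}
Suppose $c\ne c'$, $\langle c,c'\rangle>0$, and $[c\,c']$ lies in $\{1<|\cdot|<10\}$. Let $x\approx c$ at an admissible scale.
\begin{enumerate}
\item If $|x\,x'|\le|c\,c'|+\tau$ and $|G(x')\,c'|\le\tau$, then $x'\approx c'$.
\item Let $1\le\lambda\le2$, and let $c_\lambda$ lie the fraction $1/\lambda$ of the way along $[c\,c']$. If $x'\approx c'$, then the corresponding point of any $[x\,x']$ is $\approx c_\lambda$. If $m\approx c_\lambda$, then $\Phi_x^\lambda m\approx c'$.
\end{enumerate}
The estimates are uniform over compact sets of pairs $(c,c')$.
\end{lem}

\begin{proof}
(1) Extend $[c'\,c]$ slightly beyond $c$ to $c''$, and set $x''=\iota(c'')$. Since $G$ is short, $|x''\,x'|\ge|c''\,c'|-\tau$. Thus $\tilde\angle^0[x;x'',x']$ and $\tilde\angle^0[x;x'',\iota(c')]$ are both $\ge\pi-\tau$. By $(1+3)$-point comparison, $\tilde\angle^0[x;x',\iota(c')]\le\tau$.

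(2) Since $[c\,c']$ is unique, $G$ sends the corresponding point to within $\tau$ of $c_\lambda$. So (1) applies to it. The dilation $\Phi_x^\lambda$ takes this point to $x'$, and is $2$-Lipschitz.
\end{proof}

The map $\iota$ need not be continuous. Locally we can replace it by a continuous map.

\begin{lem}\label{lem:disc}
There is an absolute constant $\rho>0$ with the following property. On any closed ball $D\subset P$ of radius $\rho$, there is a continuous map $s:D\to Y$ with $s(\xi)\approx2\xi$ at scale $1$.
\end{lem}

\begin{proof}
Let $a$ be the center of $D$. Choose $c_1,\dots,c_{17}\in C$ near $2a$, in linearly independent directions from $2a$. Near $2a$, set $\phi_j^t=\exp_{c_j}(e^t\log_{c_j})$ for $|t|$ small. For $c_0$ near $2a$, the map
\[
(t_1,\dots,t_{17})\mapsto\phi_{17}^{t_{17}}\circ\dots\circ\phi_1^{t_1}(c_0)
\]
is a local diffeomorphism near $0$. Fix a small $t>0$, and choose $c_0$ so that $(t,\dots,t)\mapsto2a$. For small $\rho$, the inverse gives continuous functions $t_j:D\to(0,\log2)$ representing $2\xi$. Define
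\[
s(\xi)=\Phi_{\iota(c_{17})}^{\exp t_{17}(\xi)}\circ\dots\circ\Phi_{\iota(c_1)}^{\exp t_1(\xi)}\bigl(\iota(c_0)\bigr),
\]
and apply Lemma \ref{lem:shadow}(2) seventeen times. The constants do not depend on $a$, since $P$ is homogeneous.
\end{proof}

\section{Minimum points}\label{sec:min}

Given a frame $a_1,a_2,a_3$, write $b_j=b_{a_j}$, and let $\beta_j\le b_j$ be the Busemann function of $\gamma_{a_j}$.

\begin{prop}\label{prop:center}
For every frame, there is $y\in Y$ with $|p\,y|\le10$ that minimizes each of $b_1,b_2,b_3$. Moreover, $\beta_2+\beta_3$ is bounded below.
\end{prop}

\begin{proof}
\setcounter{claim}{0}
Let $s:D\to Y$ be given by Lemma \ref{lem:disc}, with $D$ centered at $a_1$. Let $h$ be either $b_2+b_3$ or $\beta_2+\beta_3$.

\begin{claim}\label{c:hopf}
The map $s|\partial D$ takes values in $\{h>0\}$, and is not contractible there.
\end{claim}

By (\ref{eq:tight}), $\beta_j(s(\xi))\ge2\langle a_j,\xi\rangle-\tau$. So $h\circ s\ge2\sin\rho-\tau>0$ on $\partial D$. By (\ref{eq:G}), $G_p$ maps $\{h>0\}$ into the complement of the ray $\R_{\ge0}\,a_1$. This complement projects radially to $P-\{a_1\}$. The resulting map $\partial D\to P-\{a_1\}$ is $\tau$-close to the inclusion, so it represents the Hopf map.

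\begin{claim}\label{c:min}
If $s':D\to Y$ is continuous and has the property in claim \ref{c:hopf}, then $s'(D)$ contains a minimum point of $h$ on $Y$.
\end{claim}

Otherwise there is $z$ with $h(z)<\min h\circ s'$. By (\ref{eq:grow}),
\[
h\circ\Phi_z^\lambda\circ s'\ge h\circ s'+(\lambda-1)\bigl(\min h\circ s'-h(z)\bigr).
\]
As $\lambda$ grows, the boundary stays in $\{h>0\}$, and eventually the whole disc lies there. This contracts $s'|\partial D$, a contradiction.

In particular, $\beta_2+\beta_3$ is bounded below.

\begin{claim}\label{c:sum}
Set $m_j=\inf b_j$ and $m_{jk}=\inf(b_j+b_k)$. These numbers are finite, and $m_{jk}=m_j+m_k$.
\end{claim}

By claim \ref{c:min} and symmetry, the $m_{jk}$ are finite. So is $m=\inf(b_1+b_2+b_3)$, since $2m\ge m_{12}+m_{13}+m_{23}$.

By (\ref{eq:perp}), claim \ref{c:min} applies to $\Psi_{a_1}^t\circ s$ and $h=b_2+b_3$. It gives points $y_t\in\Psi_{a_1}^t(s(D))$ with $h(y_t)=m_{23}$. By (\ref{eq:down}), $b_1(y_t)\to m_1$ as $t\to\infty$. Therefore $m_1$ is finite and $m=m_1+m_{23}$. Adding the three equations of this form gives $3m\le\sum m_j+2m$. Thus $m=\sum m_j$, and the claim follows.

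\smallskip
By claims \ref{c:min} and \ref{c:sum} and symmetry, $b_1$ has a minimum point $q\in B(p,3)$. Since $s(D)\subset B(p,3)$, inequality (\ref{eq:down}) gives $|p\,y_t|\le9$. In each $X_i$, take a point that maximizes $\sum_j\dist_{q_{a_j,i}}$ on the closed ball of radius $10r_i$ about $p_i$. The ultralimit $y$ of these points satisfies $\sum b_j(y)\le\sum b_j(y_t)$ for all $t$. So $b_j(y)=m_j$ for each $j$.
\end{proof}

\begin{cor}\label{cor:close}
Every horizontal ray $\sigma$ over $\xi$ satisfies
\[
\limsup_{t\to\infty}\,|\sigma(t)\,\gamma_\xi(t)|/t\le\tau .
\]
\end{cor}

\begin{proof}
Extend $\xi=a_1$ to a frame. Along $\sigma$, the function $\beta_3\le b_3$ is bounded above. So by Proposition \ref{prop:center}, $\beta_2$ is bounded below along $\sigma$.

The function $F(s,t)=|\sigma(s)\,\gamma_{a_2}(t)|^2-s^2-t^2$ is concave in $s$, and $F(s,t)/t\to-2\beta_2(\sigma(s))$ as $t\to\infty$. For $t\ge s>0$ we have $F(t,t)\le F(0,t)+\frac ts\,(F(s,t)-F(0,t))$. Hence
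\[
\limsup_{t\to\infty}F(t,t)/t^2\le\tfrac2s\,\bigl(\beta_2(\sigma(0))-\beta_2(\sigma(s))\bigr).
\]
Letting $s\to\infty$ gives $\limsup|\sigma(t)\,\gamma_{a_2}(t)|/t\le\sqrt2$.

Work at a large scale $R$ admissible for $\sigma(0)$. Let $m$ be a midpoint of $\iota(2a_2)$ and $\sigma(2R)$. By compactness, $G(m)$ is within $\tau$ of some midpoint $c$ of $2a_2$ and $2a_1$. Lemma \ref{lem:shadow}(1) gives first $m\approx c$, and then $\sigma(2R)\approx2a_1$.
\end{proof}

\section{Normal rays}\label{sec:normal}

In this section we fix $a\in P$ and a minimum point $y$ of $b_a$. Set $G=G_y$ and $b=b_a-b_a(y)$, so that
\[
0\le b\le\langle a,G\rangle .
\]
The set $K=\{b=0\}$ is convex and contains $G^{-1}(a^\perp)$. For $x\in K$, let $U(x)$ be the set of $a$-rays from $x$, with the angle metric. It is complete, by hinge comparison.

If $G(x)\in a^\perp-\{o\}$, then $G$ takes $a$-rays from $x$ to normal rays. This defines a map $\theta_x:U(x)\to S_{G(x)}$, which does not increase angles.

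\begin{defn}
The point $x$ is \emph{full} (for $a$) if $G(x)\in a^\perp-\{o\}$ and $\theta_x$ is onto. By Lemma \ref{lem:ls}, $\theta_x$ is then an isometry.
\end{defn}

Let $z,x\in K$ and $\gamma\in U(x)$. By (\ref{eq:grow}), the short curve
\[
\gamma^\lambda(t)=\Phi_z^\lambda\gamma(t/\lambda)
\]
satisfies $b(\gamma^\lambda(t))\ge t$. So if $x'=\Phi_z^\lambda x$ lies in $K$, then $\gamma\mapsto\gamma^\lambda$ is a map $U(x)\to U(x')$ that does not increase angles. We call it \emph{transport}.

In particular, transport is defined whenever $x$ is an interior point of a geodesic $[z\,x']\subset K$. Let $\ell=|z\,x'|$. Apply (\ref{eq:dil}) to $\gamma(t/\lambda)$ with $q=\gamma(t)$, using $|z\,\gamma(t/\lambda)|\le(\ell+t)/\lambda$ and $|z\,\gamma(t)|\ge t$. The result is
\begin{equation}\label{eq:small}
|\gamma(t)\,\gamma^\lambda(t)|^2\le\ell^2+2\ell t .
\end{equation}

\begin{lem}\label{lem:prop}
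Let $z\in K$, and let $x$ be full. If $G(\Phi_z^\lambda x)\ne o$ for $1\le\lambda\le\Lambda$, then $\Phi_z^\Lambda x$ is full.
\end{lem}

\begin{proof}
Consider those $\lambda\in[1,\Lambda]$ for which $G(\Phi_z^\lambda x)\in a^\perp$ and the curves $G\circ\gamma^\lambda$, $\gamma\in U(x)$, include all the normal rays at this point. They form a set that contains $1$. This set is closed, since $U(x)$ is compact.

Let $\lambda$ be near a member of this set. Lemma \ref{lem:valley}, with $W=\{G\gamma^\lambda(1)\}$, gives $G(\Phi_z^\lambda x)\in a^\perp$. Thus transport is defined. Followed by $\theta$, it gives a map $U(x)\to S^7$ that does not increase angles. By continuity, the image lies in no closed hemisphere. By Lemma \ref{lem:ls} this map is an isometric embedding of $U(x)\cong S^7$, hence onto. So the set is also open.
\end{proof}

\begin{prop}\label{prop:full}
Let $\sigma$ be a horizontal ray over $\xi\perp a$ starting at a point of $K$. If $G\circ\sigma$ avoids $o$ on $[s,\infty)$, then $\sigma(s)$ is full.
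\end{prop}

\begin{proof}
\setcounter{claim}{0}
The ray lies in $K$. Dilations centered at $\sigma(4R)$ carry $\sigma(3R)$ back along $\sigma$. So by Lemma \ref{lem:prop}, it suffices to show that $\sigma(3R)$ is full for large $R$.

Take a frame with $a_1=a$ and $a_2=\xi$. Decrease $\eps_1$ in Theorem \ref{thm:gap} until it is less than $1/10$, and less than the $\delta$ of Lemma \ref{lem:valley} for $|c_0|=3$. Fix an $(\eps_1/2)$-dense set $w_1,\dots,w_n\in S^7$. By (\ref{eq:labels}), the point $E_{u,v}(0,x_2,x_3)$ depends on $u,v$ only through $v\bar u$. When $v\bar u=w_j$, we denote it by $e_j(x_2,x_3)$.

For $\eta\perp a$, the $\eta$-rays from $y$ lie in $K$. So by Corollary \ref{cor:close}, at every large scale $R$ we have $k_2=\sigma(3R)\approx3a_2$, and there is $k_3\in K$ with $k_3\approx3a_3$. Likewise, $K$ contains points $\approx e_j(1,4)$, $e_j(-2,4)$, $e_j(4,1)$ and $e_j(4,-2)$ for every $j$. Fix such a scale, admissible for $y$, and set
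\[
\mathcal X=K\cap\bigl(B(k_2,\eps)\cup B(k_3,\eps)\bigr).
\]

Let $x\in K$ with $x\approx3a_2$, and let $\gamma\in U(x)$. By compactness, $G\circ\gamma$ is $\tau$-close on $[0,1]$ to a normal ray at $3a_2$. By Lemma \ref{lem:shadow}(1), there is $u\in S^7$ with $\gamma(t)\approx E_{u,1}(t,3,0)$ for $\frac14\le t\le1$. Call $u$ the \emph{phase} of $\gamma$. It is determined up to $\tau$ by any one of these points. If $x\approx3a_3$, define the phase $v$ in the same way by $\gamma(t)\approx E_{1,v}(t,0,3)$.

\begin{claim}\label{c:transport}
For each $m\in\mathcal X$ there are $m'\in\mathcal X$ and maps $f_1,\dots,f_n:U(m')\to U(m)$ that do not increase angles. Up to $\tau$, the map $f_j$ multiplies phases on the left by $\bar w_j$ if $m$ is near $k_2$, and by $w_j$ if $m$ is near $k_3$.
\end{claim}

The two cases are symmetric, so let $m$ be near $k_2$. Fix $j$, and take $z,z'\in K$ with $z\approx e_j(1,4)$ and $z'\approx e_j(-2,4)$. Let $x$ be a midpoint of $z$ and $m$, and let $m_j$ be a midpoint of $z'$ and $x$. By Lemma \ref{lem:shadow}(2), $x\approx e_j(2,2)$ and $m_j\approx3a_3$.

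Transport by $\Phi_{z'}^2$ and then by $\Phi_z^2$ maps $U(m_j)$ to $U(m)$. Suppose $\gamma\in U(m_j)$ has phase $v$, and set $u=\bar w_jv$, so that $v\bar u=w_j$. By Lemma \ref{lem:shadow}(2), the point $\gamma(\frac14)$ and its two successive images are
\[
\approx E_{u,v}(\tfrac14,0,3),\qquad\approx E_{u,v}(\tfrac12,2,2),\qquad\approx E_{u,v}(1,3,0).
\]
So the transported ray has phase $u$.

It remains to reach all the $m_j$ from one point. Set $x^0=k_3$. Let $x^j$ be an interior point of $[x^{j-1}\,m_j]$ at distance $<\eps/n$ from $x^{j-1}$; if these endpoints coincide, let $x^j=x^{j-1}$. We can transport from $x^j$ to both $x^{j-1}$ and $m_j$. Hence we can transport from $m'=x^n\in\mathcal X$ to each $m_j$ in at most $n$ steps, along geodesics of length $\le\tau$. By (\ref{eq:small}), this changes phases by at most $\tau$.

\begin{claim}\label{c:isom}
Each $m\in\mathcal X$ has $G(m)\in a^\perp$. The maps $\theta_m$ and $\theta_m\circ f_j$ preserve angles. For each $\gamma\in U(m')$, the set $\{\theta_mf_j\gamma\}_j$ is $\eps_1$-dense.
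\end{claim}

By claim \ref{c:transport}, the phases of the rays $f_j\gamma$ are $(\eps_1/2+\tau)$-dense. So Lemma \ref{lem:valley} gives $G(m)\in a^\perp$. We may identify $S_{G(m)}$ isometrically with $S^7$ so that $\theta_m$ agrees with the phase up to $\tau$. The last assertion follows.

Applying this to $m'$ as well, we see that the phases of $U(m')$ are $\eps_1$-dense. So each $\theta_m\circ f_j$ has $2\eps_1$-dense image. Now apply Lemma \ref{lem:ls}.

\begin{claim}
Every point of $\mathcal X$ is full.
\end{claim}

Consider the compact sets $g\bigl(\overline{\theta_mU(m)}\bigr)\subset S^7$, where $m\in\mathcal X$ and $g\in O(8)$. Let $\mathcal A$ be the closure of this family in the Hausdorff metric. Angle-preserving maps between subsets of $S^7$ extend to elements of $O(8)$. So by claim \ref{c:isom} and compactness, for each $A\in\mathcal A$ there are $A'\in\mathcal A$ and $g_1,\dots,g_n\in O(8)$ such that $g_jA'\subset A$, and $\{g_jv\}_j$ is $\eps_1$-dense for each $v\in A'$.

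Choose $A\in\mathcal A$ to maximize $I(A)=\int_{S^7}\dist_A$. Then $I(A')\le I(A)\le I(g_jA')=I(A')$, so $g_jA'=A$ for every $j$. Thus the symmetry group of $A$ contains all the $g_jg_1^{-1}$, and has an $\eps_1$-dense orbit. By Theorem \ref{thm:gap}, $A=S^7$.

Hence $I$ vanishes on $\mathcal A$, and each $\theta_m$ has dense image. Since $\theta_m$ preserves angles and $U(m)$ is complete, $\theta_m$ is onto.
\end{proof}

\section{Holonomy}\label{sec:hol}

We keep the notation $G=G_y$. A \emph{lift} of a geodesic or quadrant of $C$ is an isometric embedding into $Y$ that $G$ carries to it. We use the following uniqueness principle.

\begin{itemize}
\item[(U)] Two lifts of a geodesic with the same initial point coincide, provided an initial segment of one of them extends backward as a lift.
\end{itemize}
Indeed, $G$ is short, so the backward extension also extends the other lift as a geodesic. Since geodesics do not branch, the lifts agree.

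\begin{lem}\label{lem:quad}
Suppose $y$ minimizes $b_a$.
\begin{enumerate}
\item Let $E$ be a flat with $E(0,0,1)=a$. Let $x,x'$ be full points over $E(\mathbf x,0)$ and $E(\mathbf x',0)$, where $\mathbf x\cdot\mathbf x'>0$ and $|x\,x'|=|\mathbf x-\mathbf x'|$. Let $\gamma,\gamma'$ be the $a$-rays from $x,x'$ over $E(\mathbf x,t)$ and $E(\mathbf x',t)$. Then
\[
|\gamma(t)\,\gamma'(t')|=|(\mathbf x,t)-(\mathbf x',t')| .
\]
\item Let $\sigma$ be a horizontal ray from $y$ over $\xi\perp a$. Every quadrant $Q$ from $\xi$ to $a$ has a unique lift $\tilde Q$ with $\tilde Q(s,0)=\sigma(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At a full point, the $a$-rays over two opposite normal directions form a local geodesic. Any lift of a geodesic from that point makes angles with these two rays that sum to $\pi$. Each of the two angles is at least the corresponding angle in $C$, so both equal the angles in $C$.

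Apply this to $[x\,x']$ at $x$. Hinge comparison gives $|x'\,\gamma(t)|\le|(\mathbf x',0)-(\mathbf x,t)|$. Equality holds because $G$ is short. So $[x'\,\gamma(t)]$ lifts the unique geodesic between the image points, which is the image under $E$ of a segment. Applying the same argument to this geodesic at $x'$ gives (1).

(2) By Proposition \ref{prop:full}, $\sigma(s)$ is full for $s>0$. Let $\tilde Q(s,\cdot)$ be the $a$-ray from $\sigma(s)$ over $Q(s,\cdot)$. By (1), $\tilde Q$ is isometric, and it extends to $s=0$ by completeness. Uniqueness follows from (U).
\end{proof}

\begin{thm}\label{thm:cone}
Suppose $y$ minimizes $b_1,b_2,b_3$ for some frame. Then $y$ minimizes every $b_\xi$, and there is exactly one horizontal ray $\sigma_\xi$ from $y$ over each $\xi$. The map $\iota_y(t\xi)=\sigma_\xi(t)$ embeds $C$ isometrically in $Y$, and
\begin{equation}\label{eq:polar}
|q\;\sigma_\xi(t)|^2\le|q\,y|^2+t^2\qquad\text{for all }q\in Y .
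\end{equation}
\end{thm}

\begin{proof}
\setcounter{claim}{0}
Let $A_j$ be the nonempty set of horizontal rays from $y$ over $a_j$. Given $\sigma\in A_j$, lift the quadrant from $a_j$ to $a_k$ with label $u$ along $\sigma$. The other side of the lift is a ray $H_{jk}(u)\sigma\in A_k$. By uniqueness of lifts, $H_{jk}(u)$ is a bijection with inverse $H_{kj}(\bar u)$.

\begin{claim}\label{c:triangle}
$H_{13}(wu)=H_{23}(w)\circ H_{12}(u)$ for all $u,w\in S^7$.
\end{claim}

Set $v=wu$. Let $\tilde Q$ be the lift along $\sigma\in A_1$ of the quadrant from $a_1$ to $a_2$ with label $u$. For $s>0$, the points $\tilde Q(s,0)$, $\tilde Q(s,s)$ and $\tilde Q(0,s)$ lie on horizontal rays, and so are full for $a_3$. Take the $a_3$-rays from them over $E_{u,v}(s,0,t)$, $E_{u,v}(s,s,t)$ and $E_{u,v}(0,s,t)$. By Lemma \ref{lem:quad}(1), the first and last stay within $2s$ of each other. By (\ref{eq:labels}), as $s\to0$ they converge to $H_{13}(v)\sigma$ and $H_{23}(w)H_{12}(u)\sigma$.

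\begin{claim}\label{c:trivial}
$H_{jk}(u)$ does not depend on $u$.
\end{claim}

Set $\chi(u)=H_{12}(1)^{-1}H_{12}(u)$, a permutation of $A_1$. By claim \ref{c:triangle},
\[
H_{13}(u)=H_{23}(1)H_{12}(u),\qquad H_{23}(w)=H_{23}(1)H_{12}(w)H_{12}(1)^{-1}.
\]
Substituting these in claim \ref{c:triangle} gives $\chi(wu)=\chi(w)\chi(u)$. By Lemma \ref{lem:oct}, $\chi$ is trivial. The other cases follow by reordering the frame.

\begin{claim}\label{c:polar}
Every ray from $y$ in a lifted quadrant from $a_j$ to $a_k$ satisfies (\ref{eq:polar}).
\end{claim}

By claim \ref{c:trivial}, the lifts of two opposite quadrants along one ray share both sides. They therefore define an even map $\tilde Q:\R^2\to Y$ that takes lines missing $0$ to local geodesics. The function $|q\;\tilde Q(\mathbf x)|^2-|\mathbf x|^2$ is concave on these lines, and hence on all lines by continuity. Being even, it is greatest at $0$.

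\begin{claim}\label{c:unique}
If $\xi\perp a_3$, then there is only one horizontal ray from $y$ over $\xi$, and $y$ minimizes $b_\xi$.
\end{claim}

First let $\sigma\in A_1$ and $\sigma'\in A_3$. By claim \ref{c:polar}, $|\sigma(t)\,\sigma'(t)|\le\sqrt2\,t$. So $[\sigma(t)\,\sigma'(t)]$ lifts a geodesic in some quadrant. The lift of that quadrant along $\sigma$ contains another lift of this geodesic, which extends backward into the lift of the opposite quadrant. By (U), $\sigma'(t)=(H_{13}\sigma)(t)$. Hence $A_3$ has only one element.

Now lift a quadrant from $\xi$ to $a_3$, and its opposite, along two horizontal rays over $\xi$. All four lifts share their second side. By (U), applied to the curves $s\mapsto\tilde Q(s,t)$ for $t>0$, the two rays coincide.

The point $\xi$ lies in a quadrant from $a_1$ to $a_2$. So the unique horizontal ray over $\xi$ satisfies (\ref{eq:polar}), and its Busemann function is nonnegative. By uniqueness it is a $\xi$-ray. Thus $b_\xi\ge b_\xi(y)$.

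\smallskip
By claim \ref{c:unique}, the hypothesis of the theorem passes to every frame containing $a_3$. Given $\zeta\in P$, choose $\xi$ orthogonal to $\zeta$ and $a_3$. Apply claim \ref{c:unique} to a frame that contains $a_3$ and has $\xi$ as its third member. It shows that $y$ minimizes $b_\zeta$.

So the claims apply to all frames. Any two points of $P$ lie in a quadrant, and Lemma \ref{lem:quad}(2) now shows that $\iota_y$ is isometric.
\end{proof}

\section{Splitting}

\begin{prop}\label{prop:split}
Every finite-dimensional blow-up $Y$ splits off $C$.
\end{prop}

\begin{proof}
\setcounter{claim}{0}
Take $y$ from Proposition \ref{prop:center}, set $G=G_y$, and subtract constants so that all $b_\xi(y)=0$. By Theorem \ref{thm:cone},
\[
0\le b_\xi\le\langle\xi,G\rangle\qquad\text{for all }\xi .
\]
Let $N$ be the common zero set of the $b_\xi$. It is closed and convex, and contains $G^{-1}(o)$. For each $z\in N$, Theorem \ref{thm:cone} gives an isometric embedding $\iota_z:C\to Y$. Here $t\mapsto\iota_z(t\xi)$ is the unique $\xi$-ray from $z$.

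\begin{claim}\label{c:product}
$|\iota_z(c)\;\iota_{z'}(c')|^2=|z\,z'|^2+|c\,c'|^2$ for $z,z'\in N$.
\end{claim}

The concave function $|q\;\iota_z(t\xi)|^2-t^2$ has asymptotic slope $\ge-2b_\xi(q)$. Thus
\[
|q\;\iota_z(t\xi)|^2\ge|q\,z|^2+t^2-2t\,b_\xi(q).
\]
Taking $q=z'$ and using (\ref{eq:polar}) proves the claim when $c'=o$, and by symmetry when $c=o$. Taking $q=\iota_{z'}(c')$, where $b_\xi(q)\le\langle\xi,c'\rangle$, then proves the inequality $\ge$ in general.

Let $m$ be an interior point of $[z\,z']$, with $\Phi_z^\lambda m=z'$. Transport preserves $\xi$-rays, so $\Phi_z^\lambda\iota_m(c'/\lambda)=\iota_{z'}(c')$. Apply (\ref{eq:dil}) with $q=\iota_m(c)$. The three distances on its right side are known, and we get
\[
|\iota_m(c)\;\iota_{z'}(c')|^2\le|m\,z'|^2+|c\,c'|^2 .
\]
By symmetry, $|\iota_m(c)\;\iota_z(c)|\le|m\,z|$. Now let $m\to z$.

\begin{claim}\label{c:allfull}
If $G(x)=s\xi$ with $s>0$, then $x$ is full for every $a\perp\xi$.
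\end{claim}

A $\xi$-ray $\sigma$ from $x$ has $|G\sigma(t)|\ge b_\xi(\sigma(t))\ge t$. So Proposition \ref{prop:full} applies.

\begin{claim}\label{c:foot}
For such $x$, there is $z\in G^{-1}(o)$ with $|x\,z|\le s$.
\end{claim}

Restrict a flat to a coordinate plane, to obtain $E:\R^2\to C$ with $E(1,0)=\xi$. By claim \ref{c:allfull}, the ray $t\mapsto E(s,t)$ has a lift $\gamma$ from $x$. Fix $L>0$, and let $\eta\in P$ be the direction of $E(L,-s)$. Then $G\gamma(L)\perp\eta$, and for $0\le\delta\le L$,
\[
\langle\eta,G\gamma(L-\delta)\rangle=\vartheta\delta,\qquad\text{where }\vartheta=s/\sqrt{s^2+L^2}<s/L .
\]

Let $\delta$ be small. Follow the line through $(s,L-\delta)$ perpendicular to that vector, until it meets the ray $\R_{\ge0}\,(s,L)$. This segment has length $\vartheta\delta+o(\delta)$. By claim \ref{c:allfull}, its image under $E$ lifts from $\gamma(L-\delta)$, and the endpoint $k$ of the lift is full for $\eta$. Fix $\delta$ so small that $|k\;\gamma(L-\delta)|<s\delta/L$.

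For $1\le\lambda\le L/\delta$, the dilation $\Phi_{\gamma(L)}^\lambda$ takes $\gamma(L-\delta)$ to $\gamma(L-\lambda\delta)$. It takes $k$ to a point at distance $<s$ from $\gamma(L-\lambda\delta)$. Since $|G\circ\gamma|\ge s$, the trajectory of $k$ avoids $G^{-1}(o)$. By Lemma \ref{lem:prop}, its endpoint $k_L$ satisfies $G(k_L)\perp\eta$, and $|x\,k_L|<s$.

As $L\to\infty$, we have $\eta\to\xi$. Since $Y$ is proper, the $k_L$ have a limit point $z$. Then $G(z)\perp\xi$, and $s^2\ge|x\,z|^2\ge|G(x)\,G(z)|^2=s^2+|G(z)|^2$. So $G(z)=o$.

\begin{claim}\label{c:onto}
With $x$ and $z$ as in claim \ref{c:foot}, $x=\iota_z(s\xi)$.
\end{claim}

For every $\zeta\in P$ we have $|G\iota_z(t\zeta)|\le t\le\langle\zeta,G\iota_z(t\zeta)\rangle$. Hence $G\circ\iota_z=\id$. Take $a\perp\xi$. By (\ref{eq:polar}), $|\iota_z(sa)\;x|\le\sqrt2\,s$. So $[\iota_z(sa)\;x]$ lifts a geodesic from $sa$ to $s\xi$. The image of that geodesic under $\iota_z$ is another lift, and an initial segment of it extends backward. The claim follows from (U).

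\smallskip
By claims \ref{c:product} and \ref{c:onto}, the map $(c,z)\mapsto\iota_z(c)$ is an isometry of $C\times N$ onto $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $T$ be the asymptotic cone of $Y$, and fix $p\in Y$. For each $\xi\in P\subset T$, choose a ray $\gamma_\xi$ from $p$ that represents $\xi$.

On the compact set of pairs of rays from $p$, the model angle at distance $R$ decreases to the angle in $T$ as $R\to\infty$. The limit is continuous, being a pseudometric bounded by the model angle at distance $1$. By Dini's theorem the convergence is uniform.

Set $X_i=i^{-1}Y$ and $q_{\xi,i}=\gamma_\xi(i)$. For a fixed large $R$ and all large $i$, the pair $(p,R/i)$ is $\eps_0$-tight in $X_i$. The corresponding blow-up is $R^{-1}Y$, and Proposition \ref{prop:split} applies.
\end{proof}

\section{Persistence}

We return to the sequence $X_i\to T$ of Section \ref{sec:blow}. The next proposition passes from one scale to a smaller one with the same $\eps$.

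\begin{prop}\label{prop:descent}
Fix $\eps\le\eps_0$ and $0<\delta<\frac12$. There are $r_*>0$ and $i_*$ with the following property. Suppose $i\ge i_*$, $(p,r)$ is $\eps$-tight in $X_i$, and $|o_i\,p|,\,r\le r_*$. Then there is $p'\in X_i$ with $|p\,p'|\le11r$ such that $(p',r)$ and $(p',\delta r)$ are $\eps$-tight.
\end{prop}

\begin{proof}
Otherwise, along a subsequence, there are counterexamples $(p_i,r_i)$ with $p_i\to o$ and $r_i\to0$. Let $Y$ be their blow-up. Take $y$ from Proposition \ref{prop:center}, with its representing sequence $(y_i)$. Choose any geodesics $[y_i\,q_{\xi,i}]$.

Suppose $\lim_\omega\xi_i=\xi$, and let $\sigma$ be the ray in $Y$ given by the geodesics $[y_i\,q_{\xi_i,i}]$. If $\mu t<1$, the dilation $\Phi_{y_i}^{\mu/r_i}$ takes the point at distance $tr_i$ on such a geodesic to the point at distance $\mu t$. The latter points converge to $\mu t\xi\in T$. By the definition of $G_y$, the ray $\sigma$ is horizontal over $\xi$. So $\sigma=\sigma_\xi$ by Theorem \ref{thm:cone}.

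Now $\iota_y$ is isometric, and the sequence $\xi_i$ was arbitrary. Therefore the model angles of the chosen geodesics, at distances $r_i$ and $\delta r_i$, converge along $\omega$ to $|\xi\,\eta|_P$, uniformly in $\xi$ and $\eta$. Also $|p\,y|\le10$. Thus $p'=y_i$ has the required properties for $\omega$-almost all $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
Rescale the $X_i$ by factors that tend to infinity slowly enough. We are then in the setting of Section \ref{sec:blow}, with $T=T_xX$.

Fix $\eps\le\eps_0$ and $\delta<1/100$, and then $0<r\le r_*/22$. For large $i$ the pair $(o_i,r)$ is $\eps$-tight, since geodesics from $o$ in $T$ are unique. Set $p^0=o_i$ and $r^k=\delta^kr$. By induction, Proposition \ref{prop:descent} gives points $p^k\in X_i$ such that
\[
|p^k\,p^{k+1}|\le11r^k,\qquad(p^{k+1},r^k)\text{ and }(p^{k+1},r^{k+1})\text{ are $\eps$-tight.}
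\]
These points stay within $22r$ of $o_i$. They converge to a point $x_i$, and $|x_i\,p^{k+1}|\le22\delta r^k$.

Keep $i$ fixed, rescale $X_i$ by $1/r^k$, and take an ultralimit in $k$ based at $x_i$. The points $\gamma_\xi(r^k)$ for the pairs $(p^{k+1},r^k)$ give vectors $v_\xi\in T_{x_i}X_i$. Their lengths are within $22\delta$ of $1$, and their mutual distances are within $\eps$ of the distances in $C$ between the points $\xi$. So the directions of the $v_\xi$ define a map $P\to\Sigma_{x_i}X_i$ whose distortion tends to $0$ with $\eps$ and $\delta$. Letting $\eps$, $\delta$ and $r$ tend to $0$ slowly with $i$ proves (1).

For (2), choose $k=k(i)$ so large that $(X_i/r^k,x_i)$ is within $1/i$ of $T_{x_i}X_i$. Every subsequential limit of these tangent cones is then a blow-up, defined by the pairs $(p^{k+1},r^k)$. It is finite-dimensional, so Proposition \ref{prop:split} applies.
\end{proof}

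\begin{proof}[Proof of Theorem \ref{thm:non}]
(1) Suppose the $X_i$ in Theorem \ref{thm:persist} are Riemannian. Take four equally spaced points on a closed geodesic of $P$, which has length $\pi$. Their images are unit vectors $v_1,\dots,v_4$ in a Euclidean space. As $i\to\infty$,
\[
|v_1-v_2+v_3-v_4|^2\to4-4\sqrt2<0,
\]
which is impossible.

(2) Otherwise there are approximable spaces having tangent cones that converge to $C$. Each of these cones is a limit of manifolds whose lower curvature bounds tend to $0$. A diagonal sequence shows that $C$ is approximable, contrary to (1).

(3) Let $X\in\CBB^\kappa$ be compact, and let $S^0*P$ be the spherical suspension of $P$. The products $X\times t\,(S^0*P)$ lie in $\CBB^\kappa$, have Cayley points, and converge to $X$ as $t\to0$. By (1), they lie outside the closure of the Riemannian manifolds. So this closure has empty interior.
\end{proof}

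\end{document}
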